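\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathsf}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fD}{\mathfrak D}
\newcommand{\cM}{\mathbf c_{\mathrm M}}
\newcommand{\crit}{\xi_{\mathrm{crit}}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title{Analytic continuation of the Liouville quantum gravity metric through central charge one}
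\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $\xi>0$, the Liouville quantum gravity metric $D_h^\xi$ is the scaling limit of first passage percolation with weight $e^{\xi h}$, where $h$ is the planar Gaussian free field. Above a critical value of $\xi$, this metric has a dense set of points at infinite distance from all others. It has been associated with matter central charge in $(1,25)$ on the basis of a formal analytic continuation.

We prove that the supercritical metric is the analytic continuation of the subcritical one. The joint law of the distances from one point to finitely many others, modulo scaling, depends real-analytically on $\xi\in(0,\infty)$, and so does the distance exponent $Q(\xi)$. In particular, neither has a singularity at central charge one. The critical and supercritical metrics, as functions of the field, are determined by the subcritical metrics for any interval of parameters. The proof is a convergent renormalization group expansion around the metric itself.
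\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Definition of the Liouville quantum gravity metric}

Let $h$ be a whole-plane Gaussian free field (GFF) and let $h_\ep^*$ be its heat kernel mollification at scale $\ep$. For $\xi>0$, Liouville first passage percolation gives a path $P$ the length $\int_P e^{\xi h_\ep^*}|dz|$. Ding and Gwynne \cite{DG1} showed that the median crossing distance of the unit square is $\ep^{1-\xi Q+o(1)}$, where $Q=Q(\xi)>0$ is continuous and non-increasing. They also showed that the normalized distances are tight for all $\xi$, extending \cite{DDDF}. The limit is unique \cite{GM1,DG3}. It is called the \emph{Liouville quantum gravity (LQG) metric}, and we denote it by $D_h^\xi$. Its matter central charge is
\begin{equation}\label{eq:c}
\cM=25-6Q(\xi)^2 .
\end{equation}

Let $\crit$ solve $Q=2$, so that $\cM=1$. For $\xi<\crit$ the metric induces the Euclidean topology and describes $\gamma$-LQG with $Q=2/\gamma+\gamma/2$. For $\xi>\crit$ there is an uncountable dense set of points at infinite distance from all other points. The proposal in \cite[Section 1.3]{DG1} that these metrics describe LQG with $\cM\in(1,25)$ rests on continuing \eqref{eq:c} formally. It is not evident that any observable can be continued. The topology changes at $\cM=1$, the parameter $\gamma$ has a branch point there, and the area measure has no supercritical counterpart \cite{BGS}. Our purpose is to show that distances do continue analytically.

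\subsection{Main results}

For a continuous function $f$, write $e^f\cdot D$ for the metric obtained by weighting $D$-lengths by $e^f$. In Section~\ref{sec:noise} we define a linear subspace $\mc F\subset C_c^\infty(\C)$ which is dense for the Dirichlet norm and does not depend on $\xi$.

\begin{thm}\label{thm:law}
Let $x,y_0,\dots,y_n\in\C$ be distinct, let $f\in\mc F$, and let $G:\mathbb R^n\to\mathbb R$ be bounded and Lipschitz. Then
\begin{equation}\label{eq:main}
\xi\longmapsto \E\left[G\left(\Big(\log\frac{(e^f\cdot D_h^\xi)(x,y_i)}{(e^f\cdot D_h^\xi)(x,y_0)}\Big)_{i=1}^n\right)\right]
\end{equation}
is real analytic on $(0,\infty)$.
\end{thm}

We use ratios because $h$ is defined modulo an additive constant and $D_h^\xi$ modulo a multiplicative one. The factor $e^f$ lets us recover the metric as a function of the field.

\begin{cor}\label{cor:det}
Fix $\xi_*>0$ and an open interval $I\subset(0,\crit)$. Let $\wt D_h$ be a metric which is determined by $h$, is finite on $\mathbb Q^2$, and satisfies $\wt D_{h+f}=e^{\xi_*f}\cdot\wt D_h$ for continuous $f$. The expectations \eqref{eq:main} for $\wt D_h$ are the analytic continuations to $\xi_*$ of their values on $I$ if and only if $\wt D_h$ is a.s.\ proportional to $D_h^{\xi_*}$ on $\mathbb Q^2$.
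\end{cor}

The exponent also continues through the transition.

\begin{thm}\label{thm:Q}
The function $Q$ is real analytic on $(0,\infty)$, and in particular at $\crit$.
\end{thm}

Thus \eqref{eq:c} is a true analytic continuation. Our proofs do not compute $Q$, and they give no explicit radius of convergence. Theorem~\ref{thm:law} concerns distances from a single point; we do not prove analyticity of joint laws with several starting points.

\subsection{Relation to earlier work}

The physics literature on $\cM>1$ is reviewed in \cite{GHPR}. Earlier results on the dependence on $\xi$ include continuity and comparison inequalities for $Q$ \cite{GP,DG1,CC}, and convergence of the subcritical metrics to the critical one \cite{K}. Our external inputs are the existence, uniqueness and moment bounds of \cite{DG1,P,DG3} and the confluence theorem of \cite{DG2}.

We borrow several ideas. Polymer expansions with large-field regulators are those of \cite{BY,BS}. Forcing geodesics through tubes is the method of \cite{GM1,DG3}, and our use of it in Proposition~\ref{prop:every} follows van den Berg and Kesten \cite{BK93}. Trapping arguments like Lemma~\ref{lem:merge} appear in \cite{AKM,MQ,GPS}. For $\xi<\crit$, confluence of all geodesics is studied in \cite{BK}, and the environment along a geodesic in \cite{BBG}. Lemma~\ref{lem:product} is an analog of the product theorem for adaptive distinguishers in cryptography \cite{MPR}. Lemma~\ref{lem:U} adapts arguments from \cite{GM2,DG1,P}.

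\subsection{Outline}

Changing $\xi$ amounts to changing the variance of the field. If this is done only at scales between $\ep$ and $1$, the new law has a density which is holomorphic in the parameter. For complex parameters its $L^1$ norm is exponentially large in $\ep^{-2}$, so the problem is to exhibit cancellation.

In \textbf{Section~\ref{sec:prelim}} we set up a white noise decomposition with finite range. In \textbf{Section~\ref{sec:geo}} we show that all geodesics crossing an annulus pass through finitely many \emph{wires}, whose lengths can be varied independently. We also prove a zero-one law at a typical point of a geodesic.

In \textbf{Section~\ref{sec:contr}} we measure a local perturbation by how well a single, adaptively controlled run of Dijkstra's algorithm can detect it. This seminorm is submultiplicative over separated regions. Wires make the passage to a larger scale compact. The zero-one law then shows that only one direction fails to contract, namely multiplication of the metric by a constant. In \textbf{Section~\ref{sec:RG}} we cancel this direction with a counterterm and iterate.

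In \textbf{Section~\ref{sec:real}} we identify the limit for real parameters. In \textbf{Section~\ref{sec:proofs}} we treat the endpoints of the geodesics and prove Theorem~\ref{thm:law}. Appendix~\ref{sec:app} contains two Gaussian lemmas.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation and known results}

We fix $\xi>0$ and write $D$ for $D^\xi$. Constants $C,c$ depend only on $\xi$ unless stated otherwise. Scales $r$ are powers of 2. We write $B_r(z)$ for a Euclidean ball and $\A(z;r,r')$ for an annulus, omitting $z$ when it is $0$. The distance $D(S,S';V)$ is computed using paths in $V$. The distance \emph{across} an annulus is the distance between its boundary components. The distance \emph{around} it is the infimal length of a loop separating them. We use the following facts.
\begin{itemize}
\item[(A)] \cite{DG3} If $g$ is a GFF plus a continuous function, then $D_g$ is a lower semicontinuous length metric. Lengths in an open set $U$ are determined by $g|_U$. Almost surely, $D_{g+f}=e^{\xi f}\cdot D_g$ for all continuous $f$. Also $D_g(r\cdot+z,r\cdot+z)=D_{g(r\cdot+z)+Q\log r}$.
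\item[(B)] \cite{DG1,P} Normalize $h$ to have mean zero on the unit circle. Distances across and around a fixed annulus have all positive and negative moments. Fixed points of a connected open set are at finite distance within that set.
\item[(C)] \cite[Theorem 1.7]{DG2} For fixed $x$, a.s.\ for all $0<t<s$, the leftmost geodesics from $x$ to the boundary of the filled metric ball of radius $s$ have only finitely many restrictions to $[0,t]$.
\item[(D)] \cite[Section 1.4]{DG3} Suppose $g\mapsto\wt D_g$ is a measurable map to lower semicontinuous length metrics which satisfies locality, Weyl scaling and translation covariance as in (A), and tightness across scales. Then $\wt D$ is a constant multiple of $D$. Tightness across scales holds if $\wt D$ and $D$ are bi-Lipschitz equivalent with a deterministic constant.
\end{itemize}
Summing (B) over dyadic annuli gives $c>0$, depending continuously on $(\xi,Q)$, with the following property. For fixed $x,y$ we have $\PP[D_h(x,y)>u]=O(u^{-c})$, and with probability $1-O(\rho^c)$,
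\begin{equation}\label{eq:poly}
D_h(x,\partial B_{2\rho}(x))+D_h(\text{around }\A(x;\rho,2\rho))\le\rho^{\xi Q/2},\qquad D_h(\text{across }\A(\tfrac1\rho,\tfrac2\rho))\ge\rho^{-\xi Q/2}.
\end{equation}
Paths are parametrized by length. Paths of bounded length in a compact set are equicontinuous, and length is lower semicontinuous under uniform limits. Hence finite distances in compact sets are attained.

\subsection{White-noise decomposition}\label{sec:noise}

Write $u_t=t^{-2}u(\cdot/t)$. Take a smooth, radial, compactly supported probability density $\ms b$, and set $\ms k=\ms b*\ms b_{1/2}*\ms b_{1/4}*\cdots$. We dilate $\ms b$ so that $\int\ms k^2=1/2$. Fix $\tau$ so small that $\ms k_{8\tau}$ is supported in $B_{1/100}$. For each scale $r$, let $W_r$ be an independent white noise on $\C\times[\tau r,4\tau r]$ with intensity $t^{-3}dy\,dt$. We call it \emph{shell} $r$, and set
\[
\zeta_r(x)=\int t^2\ms k_t(x-y)\,W_r(dy,dt),\qquad \Phi_r=\sum_{r'\le r}\zeta_{r'} .
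\]
Each $t$ is covered twice, so the covariance of $\sum_r\zeta_r$ is $-\log|x-x'|$ modulo constants. Thus $h$ is $\Phi_r$ plus an independent smooth function, and $D_{\Phi_r}(r\cdot,r\cdot)$ has the law of $r^{\xi Q}D_{\Phi_1}$. Each shell also carries a second noise $W'_r$, used in Section~\ref{sec:RG}.

Shifting the noise by $w$ adds $\mc Kw=\int\ms k_t*w(\cdot,t)\,dt/t$ to the field. The Cameron--Martin norm is $\|w\|^2=\int w^2t^{-3}dy\,dt$. Let $\mc F$ be the set of $\mc Kw$ with $w$ smooth, compactly supported, and nonzero in finitely many shells. It is dense, since $\ms k_t$ is an approximate identity.

A \emph{block of level} $r$ is a square $z+[0,r)^2$ with $z\in r\Z^2$. For such a block $b$, let $b^*$ be its $1000r$-neighborhood, and set
\[
[\varphi]_b=\inf\{\|w\|: w\text{ is a shift of }W_r\text{ and }\varphi-\mc Kw\text{ is constant on }b^*\}.
\]
Define $\langle\varphi\rangle_b$ in the same way with ``affine'' in place of ``constant''. The next lemma is proved in Appendix~\ref{sec:app}.

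\begin{lem}\label{lem:CM}
\begin{enumerate}
\item[(i)] For each $r$, each $f\in C_c^\infty$ equals $\mc Kw$ for a shift $w$ of the shells $\le r$. In shell $r'$, $w$ is supported within $r'/100$ of $\operatorname{supp}f$, and of $\operatorname{supp}\nabla f$ if $r'<r$.
\item[(ii)] For a unit block $b$, $\sup_{b^*}|\nabla\varphi|\le C[\varphi]_b$ and $[\varphi]_b\asymp\langle\varphi\rangle_b+\|\nabla\varphi\|_{L^2(b)}$. These are finite for polynomials. If $B$ has level $2^i\ge2$ and $b^*\subset B^*$, then $[\varphi]_b\le C2^{-i}[\varphi]_B$ and $\langle\varphi\rangle_b\le C4^{-i}\langle\varphi\rangle_B$.
\item[(iii)] $\E\exp(c[\zeta_2]_b^2)<\infty$.
\end{enumerate}
\end{lem}

One consequence is uniqueness of geodesics. Let $X$ be a distance between fixed sets, and let $f\in C_c^\infty$. The function $u\mapsto X(\text{field}+uf)$ is locally Lipschitz when finite. By (i), it is a.s.\ differentiable at $0$. Its derivative is $\xi\int f\,d\ell$, where $\ell$ is the length measure of any geodesic. So
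\begin{equation}\label{eq:unique}
\text{all geodesics have the same length measure wherever the noise is random.}
\end{equation}

\subsection{Regular annuli}

For the field under consideration, let $\psi_r$ be the field minus $\Phi_r$. Write $[\psi_r]_z$ for its norm on the level-$r$ block containing $z$, and let $\fl(z,r)=r^{\xi Q}e^{\xi\psi_r(z)}$. The \emph{column} $\mc C(z,r)$ is the noise in the shells $\le r$ over $B_{5r}(z)$. The \emph{inner column} $\mc C^\circ(z,r)$ is its part over $B_r(z)$.

\begin{lem}\label{lem:scales}
For each $p>0$ there are $\ep_0,N_0>0$ with the following property. Let $G_r$ be events of probability at least $1-\ep_0$, determined by the shells $\le r$ over $\A(z;r,5r)$. They may also depend on auxiliary randomness which is independent for separated annuli. Call $r$ \emph{regular} if $G_r$ occurs and $[\psi_r]_z\le N_0$. Given the noise outside $\mc C^\circ(z,r')$, the probability that more than half of the $j$ scales below $r'$ are irregular is at most $C(1+[\psi_{r'}]_z)^Cp^j$.
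\end{lem}
\begin{proof}
Ignore the top $15+C\log(2+[\psi_{r'}]_z)$ scales. At the remaining scales, $\psi_{r'}$ contributes at most $1$ to $[\psi_r]_z$, and everything else depends only on $\mc C^\circ(z,r')$. The events $G_r,G_{r/8},\dots$ are independent. By Lemma~\ref{lem:CM}, $\sum_r[\psi_r-\psi_{r'}]_z$ is at most a constant times a sum of $j$ i.i.d.\ variables with Gaussian tails. Chernoff's bound finishes the proof.
\end{proof}

\begin{lem}\label{lem:loop}
Almost surely, for each compact set and all $\Lambda,\delta,\ep>0$, there is $\rho>0$ such that the following holds for each point $x$ of the set. If a path of length at most $\Lambda$ joins $B_\rho(x)$ to $\partial B_\ep(x)$, then some loop in $B_\ep(x)$ of length at most $\delta$ surrounds $B_\rho(x)$ and visits a rational point.
\end{lem}
\begin{proof}
Apply Lemma~\ref{lem:scales}, a union bound over a grid, and Borel--Cantelli. For small $\rho$, each $x$ is surrounded by $c\log(1/\rho)$ disjoint annuli, each containing such a loop of length at most $C$ times the distance across it. The given path crosses all of them.
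\end{proof}

\begin{lem}\label{lem:chain}
Suppose a path $P$ is covered by finitely many balls $B_r(z)$ with $r\le\rho$, and choose a loop around each $\A(z;2r,3r)$. There is a subfamily such that $P$ crosses the annuli $\A(z;3r/2,2r)$ during disjoint time intervals, and the loops contain a path joining the $10\rho$-neighborhoods of the endpoints of $P$ (unless these neighborhoods meet).
\end{lem}
\begin{proof}
Choose a ball containing the current point, follow $P$ until it leaves $B_{2r}(z)$, and repeat. Discard the last ball. The interiors of the chosen loops cover the rest of $P$. Two overlapping Jordan domains, neither containing the other, have intersecting boundaries. So the maximal loops form a connected set.
\end{proof}

\begin{lem}\label{lem:merge}
Let $P$ be the $D_h$-geodesic between two rational points. Almost surely, if geodesics $P_n$ converge uniformly to $P|_{[s,t]}$, then they eventually contain any given compact sub-arc of $P|_{(s,t)}$.
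\end{lem}
\begin{proof}
By \eqref{eq:unique}, geodesics between rational points are unique, and so are their sub-arcs. Suppose $P'$ is the only geodesic from a rational point $q$ to a point $x$, and $q_n$ are rational with $D_h(q_n,x)\to0$. We claim that the geodesics from $q$ to $q_n$ eventually agree with $P'$ on $[0,t']$, for each $t'<D_h(q,x)$. They converge uniformly to $P'$. Fix $s'\in(t',D_h(q,x))$. A Euclidean neighborhood of $x$ is at distance greater than $s'$ from $q$. Add to $h$ a large non-negative test function, from a countable family, which vanishes near $P'$. The geodesics are unchanged for large $n$, and the ball of radius $s'$ is confined to a thin neighborhood of the simple arc $P'$. So $q_n$ is outside the filled ball, and (C) and absolute continuity prove the claim.

Use a homeomorphism of the plane to view $P$ as a horizontal segment, and fix $s<s_1<s_2<t$. By Lemma~\ref{lem:loop}, applied twice, there are rational points above $P$ which are arbitrarily $D_h$-close to $P(s_i)$. Apply the claim first from the far endpoint of $P$ to such a point $q$ near $P(s_1)$, and then from $q$ to such a point near $P(s_2)$. This gives a geodesic between rational points which consists of an arm above $P$, a segment of $P$, and a second arm above $P$. There is a similar geodesic below $P$.

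If $P_n$ is close to $P$ and misses it near $[s_1,s_2]$, then it crosses both arms of one of these geodesics. By uniqueness it contains the segment between them, a contradiction. So $P_n$ meets $P$ near both ends of $[s,t]$, and coincides with it in between.
\end{proof}

\section{Geodesics pass through wires}\label{sec:geo}

The goal of this section is to prove Propositions~\ref{prop:every} and~\ref{prop:01}.

\subsection{Setup and a first moment bound}

\begin{defn}
A \emph{setting} consists of the following data:
\begin{itemize}
\item a deterministic $\varphi$ with $[\varphi]_b<\infty$ for all unit blocks $b$;
\item an open set $O$, outside of which the noise is frozen at a typical value;
\item a compact set $V$, finitely many compact sources $S_i$ with starting times $t_i\ge0$, a compact target $S'$, and a number $T$;
\item a bounded open set $O_0$ whose closure lies in the interior of $V$, misses the sources and the target, and is at distance at least $2000$ from $O^c$.
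\end{itemize}
The field is $\varphi+\Phi_1$, and $X=\min_i(t_i+D(S_i,S';V))$. With $\ell$ the length measure of a geodesic, the \emph{rooted measure} is $\nu(d\omega,dx)=\one_{X<T}\one_{O_0}(x)\,\ell(dx)\,\PP(d\omega)$.
\end{defn}

In one place we will add a \emph{penalty} to the field. This is a continuous function $g$ with $0\le\xi g\le\log2$, such that $g(x)$ is determined by the field in $B_{10r}(x)$ and by i.i.d.\ marks on the sites of $r\Z^2$ in that ball. The marks count as part of shell $r$.

Let $X^\circ(z,\rho)$ be defined like $X$, using paths which avoid $B_\rho(z)$. Let $X^\bullet(z,\rho)$ be the least cost from the sources to $\ol B_\rho(z)$, plus the distance from this ball to the target. Whatever the metric in the ball, $X^\bullet\wedge X^\circ\le X\le X^\circ$. Set
\[
H(z,\rho)=\{X^\bullet\le X^\circ,\ X^\bullet<T\},\qquad\Delta(z,\rho)=(X^\circ\wedge T-X^\bullet\wedge T)_+ .
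\]
Both increase with $\rho$. The variables $\Delta(z,\rho)$ and $\one_{X<T}\ell(B_\rho(z))$ vanish off $H(z,\rho)$, and are at most the length of any nearby loop surrounding the ball. Below, $z$ ranges over the sites of $r\Z^2$ in a compact subset of $O_0$, and
\[
\mu_z=\Delta(z,100r)+\one_{X<T}\,\ell(B_{100r}(z))+\fl(z,r)\one_{H(z,100r)} .
\]
Let $j_0$ be a large constant. We say that variables $\Gamma_z\ge0$ with bounded fourth moments have \emph{size} $q$ if, for all $r'\ge2^{j_0}r$, their conditional $L^4$ norm given the noise outside $\mc C^\circ(z,r')$ is at most $q$ when $[\psi_{r'}]_z\le N_0$.

\begin{lem}\label{lem:dom}
Let $\Gamma_z$ have size $q$, and let $\ms Y_z\in[0,1]$ be determined by the noise outside $\mc C(z,2^kr)$. As $r\to0$ with $k$ fixed, with or without a penalty,
\begin{equation}\label{eq:dom}
\sum_z\E[\ms Y_z\Gamma_z\mu_z]\le Cq\sum_{j=0}^k16^{-j}\sum_z\E\big[\ms Y_z\one_{X<T}\,\ell(B_{2^{j+2}r}(z))\big]+Cq4^{-k}T+o(1).
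\end{equation}
The constant $C$ does not depend on the setting. In particular, if $\ms Y\ge0$ is a bounded function of finitely many shells and $0\le\chi\in C_c(O_0)$, then
\begin{equation}\label{eq:dom2}
\sum_z\chi(z)\E[\ms Y\Gamma_z\mu_z]\le Cq\,\nu[\ms Y\chi]+o(1).
\end{equation}
\end{lem}
\begin{proof}
Let $G_{r'}$ require that the $D_{\Phi_{r'}}$-distances across and around the annuli centered at $z$ with radii in $r'\{\frac32,2,3,\frac72,4\}$ be within a large constant factor of $r'^{\xi Q}$. One more condition is added below. At a regular scale, these distances for the full field are within a factor $N$ of $\fl(z,r')$.

\step{Step 1: one regular scale.} Rescale so that $z=0$ and $r'=\fl(z,r')=1$. Cut $\A(3,\frac72)$ into $n$ concentric layers. Let $f_i$ be smooth with values in $[-M,0]$, equal to $-M$ on the disk surrounded by the $i$th layer, and zero beyond the inner half of that layer.

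Suppose the scale is regular and $H(0,2)$ occurs. The two paths realizing $X^\bullet(0,2)$ have length at most $C$ in $B_{7/2}$, so they have length at most $C/n$ in some layer $i$. Add $f_i$ to the field. If $j_0$ is large, nothing changes beyond this layer, even with a penalty. Join the two paths by a loop in $\A(2,3)$. The new value of $X$ is at most
\[
X^\bullet(0,2)-2/N+C/n+Ce^{-\xi M}.
\]
For $n,M$ large, this is less than $X^\circ(0,2)\wedge T$. So the new geodesic enters $B_{7/2}$, and it has $\ell(B_4)\ge1/N$.

Write $f_i=\mc Kw_i$. Include in $G_{r'}$ a bound on the pairings of the $w_i$ with the noise outside the inner column. The Cameron--Martin formula gives, for $\ms Y\ge0$ determined outside $\mc C(z,r')$,
\begin{equation}\label{eq:one}
\E[\ms Y\,\fl(z,r');\ r'\text{ regular},\ H(z,2r')]\le C\,\E[\ms Y\one_{X<T}\,\ell(B_{4r'}(z))].
\end{equation}

\step{Step 2: the first regular scale.} Suppose $r'=2^jr$ is the first regular scale with $j\ge j_0$. Then
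\[
\mu_z\le C\,\fl(z,r')\one_{H(z,2r')}\big(1+\fl(z,r)/\fl(z,r')\big).
\]
Condition on the noise outside $\mc C^\circ(z,r')$. This determines $\fl(z,r')$, $H(z,2r')$ and the regularity of $r'$. The last factor has $L^4$ norm at most $C^j$. Use H\"older's inequality and Lemma~\ref{lem:scales} with $p$ small. The contribution of $j$ is then at most $Cq16^{-j}$ times the left side of \eqref{eq:one}.

Take $\ms Y=\ms Y_z$ for $j\le k$ and $\ms Y=1$ for $j>k$. The balls $B_{4r'}(z)$ overlap at most $C4^j$ times, and $\ell$ has mass at most $T$. The event that no scale up to a small fixed one is regular contributes $o(1)$, again by Lemma~\ref{lem:scales}. This proves \eqref{eq:dom}. Sending $r\to0$ and then $k\to\infty$ gives \eqref{eq:dom2}.
\end{proof}

\subsection{Construction of wires}

In the next lemma $\ms C$ is a closed ball, called the \emph{core}, and $\ms C'$ is the concentric open ball of half the radius. We fix a smooth $\theta:\C\to[0,1]$ which is supported in the interior of $\ms C$ and equals $1$ near $\ol{\ms C'}$. The \emph{$u$-length} of a path is its length after adding $u\theta$ to the field.

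\begin{lem}\label{lem:ref}
There are disjoint closed balls $\ms N_1,\ms N_2,\ms C\subset B_{1/2}$, open sets $\ms C\subset\ms U\Subset\ms U^+\Subset B_{1/2}$, numbers $\delta_0>0$ and $u_0\in(0,\xi^{-1}\log2)$, and an event $\ms E$ with the following properties. The balls $\ms N_i$ can be joined to $\partial B_{1/2}$ by disjoint arcs, each avoiding $\ol{\ms U^+}$ and the other ball. The event $\ms E$ has positive probability for $\Phi_1$, and it is determined by the metric in $\ol B_{1/2}$. Let $d=D(\ms N_1,\ms N_2;\ol B_{1/2})$. On $\ms E$ we have $d\le C$, and there is a path $\sigma$ with endpoints $a,b\notin\ms C$ such that the following holds for $|u|\le u_0$.
\begin{enumerate}
\item[(i)] The shortest path $P^*$ from $\ms N_1$ to $\ms N_2$ has $u$-length at most $d+\delta_0/4$.
\item[(ii)] Each path from $\ms N_1$ to $\ms N_2$ in $\ol B_{1/2}$ with $u$-length at most $d+\delta_0$ lies in $\ms U$ and meets $\ms C'$.
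\item[(iii)] If such a path is $u$-shortest in $\ms U$ between its endpoints, then it visits $a$ and $b$, and it visits $\ms C$ only in between. If $u=0$, it follows $\sigma$ from $a$ to $b$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $P$ be the $D_h$-geodesic from $0$ to $1$, and let $\ms N_1,\ms N_2$ be small rational balls around these points. By \eqref{eq:unique}, $P^*$ is unique. By Lemma~\ref{lem:merge}, it contains the middle of $P$. Choose $a,b$ inside this common part, and a small core with $\ms C'$ containing a point between them. Choose the two arcs, and then thin neighborhoods $\ms U,\ms U^+$ of $P^*\cup\ms C$.

As $\delta_0,u_0\to0$, the paths from $\ms N_1$ to $\ms N_2$ with $u$-length at most $d+\delta_0$ converge uniformly to $P^*$. This gives (i) and (ii). For a path as in (iii), take a portion around $a$ which stays away from the core. It is a $D_h$-geodesic, since a shorter replacement would again be close to $P^*$ and would avoid $\ms C$. So it contains $a$, by Lemma~\ref{lem:merge}. The same holds for $b$, and uniqueness gives the assertion about $\sigma$.

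All the sets and constants can be chosen from countable families, so one choice works with positive probability. Rescale it into $B_{1/2}$, and pass from $h$ to $\Phi_1$ by absolute continuity.
\end{proof}

\begin{defn}
We say that $(0,1)$ is a \emph{wire} if there is a finite-length path $\sigma$ with endpoints $a,b\in B_4\setminus\ms C$ such that the following holds for $|u|\le u_0$. Each $u$-shortest path in $\ol B_4$ between two boundary points which meets $\ms C$ visits $a$, $\ms C'$ and $b$. It visits $\ms C$ only between $a$ and $b$, and if $u=0$ it follows $\sigma$ there. We call $a,b$ the \emph{gates} and $\sigma$ the \emph{strand}. Wires $(z,r)$ with $z\in r\Z^2$, and their bump functions $\theta_z$, are defined by translation and scaling.
\end{defn}

\begin{lem}\label{lem:force}
Almost surely on $\ms E$, there is a finite set of smooth functions supported in $\ol B_3$ with the following properties. They come from a fixed countable family, they depend only on the metric in $\ol B_4$, and they are constant near $\ms C$. Adding any of them makes $(0,1)$ a wire with strand $\sigma$. Moreover, consider any $V\supset B_5$ and any sources, target and metric outside $B_5$ for which $H(0,2)$ occurs. Then for one of these functions $f$ and all $|u|\le u_0$, after adding $f+u\theta$ we have $X<T$ and every geodesic meets $\ms C'$.
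\end{lem}
\begin{proof}
\step{Step 1: two tubes.} Let $c_0$ be the distance across $\A(2,3)$. Take optimal paths from the sources to $\ol B_3$ and from $\ol B_3$ to the target. Let $X_1,X_2$ be their costs and $p_1,p_2\in\partial B_3$ their endpoints. Then
\[
X^\circ(0,2)\wedge T\ge X^\bullet(0,2)\ge X_1+X_2+2c_0 .
\]
The lengths of these paths in $B_{7/2}$ are bounded in terms of the metric in $\ol B_4$. Lemma~\ref{lem:loop} gives $\rho>0$ and a loop of length less than $c_0$ around each $B_{10\rho}(p_i)$, avoiding $B_2$. Hence:
\begin{itemize}
\item[$(*)$] A path from the sources to $B_{10\rho}(p_i)$ and a path from this ball to the target, both avoiding $B_2$, have total cost greater than $X_1+X_2+c_0$.
\end{itemize}
In particular $|p_1-p_2|\ge10\rho$. From a finite family depending on $\rho$, choose disjoint sets $\ms Z_1,\ms Z_2\subset\ol B_3$, each the closure of a connected open set. We require that $\ms Z_i\supset\ms N_i\cup\{p_i\}$, that $\ms Z_i\setminus B_{3-\rho}\subset B_{5\rho}(p_i)$, and that $\ms Z_i\setminus\ms N_i$ be at positive distance from $\ms U^+$. Let $\rho'<\rho$ be smaller than this distance, and smaller than the distances between $\ms Z_1,\ms Z_2,\ms C$ and from $\ms U^+$ to $\partial B_{1/2}$.

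\step{Step 2: the function.} Choose $M_1$ so that $\ms w=e^{-\xi M_1}(d+\delta_0)$ is less than $c_0$, and less than the length of any path in $\ol B_4$ of diameter $\rho'$. Choose $f_0\ge-M_1$ supported in $B_2$, equal to $-M_1$ on $\ms U$ and non-negative off $\ms U^+$. Take it so large on $\A(1,\frac32)$ that crossing this annulus costs more than a fixed loop in $\A(3,4)$. Let $f=f_0-Mg$, where $g\ge0$ is smooth and positive exactly in the interior of $\ms Z_1\cup\ms Z_2$.

Given $\Lambda,\delta'>0$, the following holds for large $M$. Suppose two points of $\ms Z_i$ are endpoints of paths of diameter at least $\rho'$ and length at most $\Lambda$ for the field plus $f_0$. Then they are surrounded by small loops which lie in a connected set of new length at most $\delta'$. Indeed, Lemma~\ref{lem:loop} gives short loops surrounding balls of some radius $\rho''$. Both loops meet a fixed finite-length path in the interior of $\ms Z_i$ which is $\rho''/2$-dense in $\ms Z_i$. The length of this path tends to zero as $M\to\infty$. We call such a connected set a \emph{shortcut}. We take $\Lambda$ large and $\delta'$ small.

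A \emph{bridge} is a path from $\ms Z_1$ to $\ms Z_2$ which otherwise avoids both. A bridge of new length at most $\ms w$ cannot travel distance $\rho'$ outside $\ms U^+$. So it is a path as in Lemma~\ref{lem:ref}(ii).

\step{Step 3: the wire property.} Take a shortest path between points of $\partial B_4$ which visits $\ms C$. Because of the loop in $\A(3,4)$, its length in $B_3$ is bounded, and it touches $\ms Z_1\cup\ms Z_2$ before and after this visit. Consider the stretch between the nearest such times. Its ends cannot be in the same $\ms Z_i$, since a shortcut would be better. So it is a bridge. Comparing it with $P^*$ and two shortcuts shows that its length is at most $\ms w$. It is $u$-shortest in $\ms U$ for the original field, since $f\le-M_1$ on $\ms U$ with equality on the bridge. Now apply Lemma~\ref{lem:ref}(iii). There is only one such stretch, because the path is simple.

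\step{Step 4: the geodesic.} Using $P^*$ and two shortcuts, the new $X$ is at most $X_1+X_2+\ms w$. So a new geodesic meets $B_2$, and its portion between the first and last visits to $\ol B_3$ has length at most $\ms w$. This portion must meet $\ms Z_1\cup\ms Z_2$, and its first and last points there are within $\rho'$ of $\partial B_3$. By $(*)$ they are not in the same $\ms Z_i$. Hence it contains a bridge of length at most $\ms w$, which meets $\ms C'$.
\end{proof}

\subsection{Frequency of wires and a zero-one law}

A \emph{germ event} is an event for the noise, the field, a path, and a point $x$ on the path, with two properties. It is invariant under dyadic translations. For each $\rho>0$, it is determined by $x$, the shells $\le\rho$ over $B_\rho(x)$, the field in $B_\rho(x)$ modulo constants, and the trace of the path in $B_\rho(x)$. For a germ event $\mc A$, consider the field $\Phi_r$ and the event $\ms E$ at scale $r$. Let $\alpha_r(\mc A)$ be $r^{-\xi Q}$ times the expectation on $\ms E$ of the length of $\{x\in\sigma\cap\ms C':\mc A\text{ holds}\}$. Then $\alpha_r(\mc A)+\alpha_r(\mc A^c)$ is a constant $\alpha>0$.

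\begin{lem}\label{lem:freq}
There is $c>0$, independent of the setting, such that for $\ms Y,\chi$ as in \eqref{eq:dom2}, and as $r\to0$ along scales with $\alpha_r(\mc A)\ge\alpha/2$,
\[
\nu\big[\ms Y\chi;\ \mc A,\ x\text{ is in the set $\ms C'$ of a wire of scale }r\big]\ge c\,\nu[\ms Y\chi]-o(1).
\]
For a suitable density of marks and trivial $\mc A$, the same holds for marked wires when the penalty is $u_0\sum\theta_z$, summed over the marked wires of scale $r$.
\end{lem}
\begin{proof}
Call $z$ \emph{tame} if $[\psi_r]_z\le N_1$, the distance around $\A(z;2r,3r)$ is at most $N_1\fl(z,r)$, and there is no mark within $20r$. If $N_1$ is large and marks are rare, the indicator that $z$ is not tame has small size. So \eqref{eq:dom2} gives
\[
\sum_z\chi(z)\,\E[\ms Y\,\fl(z,r);\ z\text{ tame},\ H(z,2r)]\ge c\,\nu[\ms Y\chi]-o(1).
\]

Condition on the marks and on the noise outside $\mc C^\circ(z,r)$. This determines the integrand. In $B_{0.9r}(z)$, the function $\psi_r-\psi_r(z)$ is produced by a shift of shell $r$ in the inner column, with norm at most $CN_1$. Germ events do not see this shell separately. So by Cameron--Martin and Cauchy--Schwarz, we may replace $\fl(z,r)$ by $\one_{\ms E}$ times the length of $\{x\in\sigma\cap\ms C':\mc A\}$, at the cost of decreasing $c$. Here $\ms E$ is centered at $z$, with lengths measured in units of $\fl(z,r)$.

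Fix a large finite subset of the family in Lemma~\ref{lem:force}. Discard the event that it does not suffice, or that one of its shifts has a very large pairing with the noise. This event has arbitrarily small size, so by \eqref{eq:dom2} we lose at most half of the sum. Now shift the noise by the appropriate $f$, and in the penalized case turn on the mark at $z$. This changes probabilities by a bounded factor and does not change $\ms Y$. Without a penalty, the new geodesic contains $\sigma$. Near each point of $\sigma\cap\ms C'$, the field changes by a bounded constant and the fine shells are unchanged, by Lemma~\ref{lem:CM}(i). So $\mc A$ is preserved. With the penalty, the geodesic meets $\ms C'$ and therefore has length at least $c\,\fl(z,r)$ where $\theta_z=1$, after we discard one more event of small size. In this case we read $\ms C'$ in the statement as the set $\{\theta_z=1\}$.
\end{proof}

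A \emph{shortest crossing} of a closed annulus is a path in it which joins the two boundary circles and is shortest in the annulus between its endpoints. A finite family of wires is \emph{complete} for the annulus if their balls $\ol B_{4r}(z)$ are disjoint and lie in its interior, and every shortest crossing meets the interior of one of their cores.

\begin{prop}\label{prop:every}
Almost surely, every non-trivial path which is shortest in some open set meets the interiors of the cores of arbitrarily small wires. Every closed annulus has a complete family of wires.
\end{prop}
\begin{proof}
Let $V$ be a rational ball and $S,S'$ small rational balls in it. Let $\chi$ be supported in the interior of $V\setminus(S\cup S')$, and let $X_\chi$ be the infimum of $\int\chi\,d\ell$ over paths from $S$ to $S'$. Let $X^r$ be the penalized distance, and let $X^{\rm free}$ be the infimal length of paths which avoid the open cores of all wires of scale at most $r_1$. For $r\le r_1$ we have $X^r\le X^{\rm free}\wedge2X$. Also $X^r-X$ is at least a constant times the length of the penalized geodesic in the sets $\{\theta_z=1\}$ of marked wires. Lemma~\ref{lem:freq} gives
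\[
\E[\ms Y(X^{\rm free}\wedge2X-X)\one_{X<T}]\ge c\,\E[\ms YX_\chi\one_{2X<T}].
\]
Since $\ms Y$ and $T$ are arbitrary, $X^{\rm free}\ge X+cX_\chi$ a.s. Suppose a geodesic from $x$ to $x'$ in the interior of $V$ avoids all these cores. Fix $\chi$ equal to $1$ on an annulus separating $x$ from $x'$, and shrink $S,S'$ to $x,x'$. Then $X\to D(x,x';V)\ge X^{\rm free}$, while $X_\chi$ stays bounded below. This contradiction proves the first assertion.

Each shortest crossing contains a crossing of the middle third of the annulus with uniformly bounded length, by comparison with two loops and a path joining them. Suppose no finite set of open cores meets all of these. Then a sequence $P_n$ of them converges to a path $P$ which avoids the open cores of all wires in the annulus. Let $P(s),P(t)$ be distinct, and distinct from the endpoints of $P$. Any path between them can be spliced into $P_n$ using the loops of Lemma~\ref{lem:loop}, so it has length at least $t-s$. Thus $P$ contains a geodesic, contradicting the first assertion.

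So every shortest crossing contains one of finitely many strands. Choose distinct points on these strands, and apply the first assertion near each point to get disjoint wires.
\end{proof}

\begin{prop}\label{prop:01}
For each germ event $\mc A$, either $\nu(\mc A)=0$ in every setting or $\nu(\mc A^c)=0$ in every setting. No fixed horizontal or vertical line carries $\nu$-mass.
\end{prop}
\begin{proof}
We may assume $\alpha_r(\mc A)\ge\alpha/2$ for arbitrarily small $r$. Lemma~\ref{lem:freq} gives $\nu[\ms Y\chi;\mc A]\ge c\,\nu[\ms Y\chi]$ for all $\ms Y,\chi$. So $\one_{\mc A}\nu\ge c\nu$, and $\nu(\mc A^c)=0$.

Lying on a dyadic translate of a given line is a germ event. If it had full measure, translation invariance would give the same for a parallel line at a non-dyadic distance. These two events are disjoint.
\end{proof}

\section{Contraction of local perturbations}\label{sec:contr}

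\subsection{Statement and setup}

We give the definitions at level $1$; at other levels they are obtained by scaling. A \emph{polymer} $Y$ is a finite union of $|Y|$ blocks. Its closed $s$-neighborhood in the sup norm is $Y^s$. Its \emph{components} are defined by linking blocks at distance at most $10$. An \emph{insertion} on $Y$ is an integrable complex function with mean zero of the shells $\le1$ over $Y^1$. This noise affects the field only in $Y^2$.

\begin{defn}
Let $V$ be compact. A \emph{probe on $V$ outside $U$} is a finite decision tree whose nodes are of two types. One type \emph{lights} a compact set $S\subset V\setminus U$ at a time $t$. The other asks whether $\ms T(S)<t$ for such a set, where $\ms T(S)=\min_i(t_i+D(S_i,S;V))$ over the sets lit so far. A set may be lit at time $t$ only if all earlier questions had thresholds at most $t$. The leaves carry complex numbers of modulus at most $1$. We identify the probe with its output $F$. It is \emph{rational} if its times are rational and its sets are rational squares.
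\end{defn}

For an insertion $K$ on $Y$ and the field $\varphi+\Phi_1$, define
\[
n(K)=\sup_F\big|\E[KF\mid\text{noise outside }Y^1]\big|,\qquad\|K\|_{Y,\varphi}=\E\,n(K),
\]
where $F$ ranges over rational probes on $Y^4$ outside $Y^3$. The variable $n(K)$ depends only on $\varphi$ and the noise over $Y^5$.

To control large $\varphi$ we use the following weight, which is constructed in Appendix~\ref{sec:app}. Let $\ol Y$ be the union of the level-$L$ blocks which meet $Y$.

\begin{lem}\label{lem:reg}
For small $\kappa>0$ there is a function $\mc G(\varphi,Y)$, increasing in $Y$ and multiplicative over components, with $\log\mc G(\varphi,Y)\asymp\kappa\sum_{b\subset Y}[\varphi]_b^2$. For large $L$ and $\zeta=\Phi_L-\Phi_1$, its level-$L$ version $\mc G_L$ satisfies
\[
\E[\mc G(\varphi+\zeta,Y)^2]^{1/2}\le C_L^{|Y|}\,\mc G_L(\varphi,\ol Y).
\]
\end{lem}

We fix a small $\kappa$ and set $\|K\|_Y=\sup_\varphi\|K\|_{Y,\varphi}/\mc G(\varphi,Y)$.

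Let $Y_0=[-35,35)^2$. For an insertion $K$ on $Y_0$, let $K_z$ be its translate to $z$, rescaled to the lattice in question. Fix a \emph{reference setting}, with distance $X_0$ and no frozen noise, in which $O_0\supset[0,1]^2$ and the rooted measure $\nu_0$ charges this square. Let $L_0$ be a large constant. For $L\gg L_0$ and $r=L_0/L$, define
\[
\beta(K)=\frac1{\ms n}\sum_{z\in r\Z^2\cap[0,1)^2}\E[K_z\cdot(X_0\wedge T)].
\]
Here $\ms n$ is chosen so that $\beta(\ms S)=1$, where $\ms S$ is the integral of $W_1$ over the unit block. By Gaussian integration by parts and Proposition~\ref{prop:01}, $\ms n\to\xi\log4\cdot\nu_0([0,1]^2)>0$ as $L\to\infty$. The goal of this section is the following.

\begin{prop}\label{prop:contr}
For each $\ep>0$ the following holds for large $L$. Let $K$ be an insertion on $Y_0$, and let $R$ be a rectangle of sites of $\Z^2$ in a level-$L$ block $B$. Then $|\beta(K)|\le C\|K\|_{Y_0}$ and
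\[
\Big\|\sum_{z\in R}K_z\Big\|_B\le\ep\|K\|_{Y_0}+C|\beta(K)|,
\]
with $C$ independent of $L$. The last term can be omitted if $R$ has a side of length at most $100$.
\end{prop}

\subsection{The product bound}

\begin{lem}\label{lem:product}
Let $K_i$ be insertions on the components $Y_i$ of $Y$. Let $F$ be a probe on $V\supset Y^4$ outside $Y^3$, which may be chosen using the noise outside $Y^1$. Then
\[
\Big|\E\Big[F\prod_iK_i\;\Big|\;\text{noise outside }Y^1\Big]\Big|\le\prod_in(K_i).
\]
The expectation of the right side is $\prod_i\|K_i\|_{Y_i,\varphi}$.
\end{lem}
\begin{proof}
Let $V_i=Y_i^4$, and let $V_0$ be $V$ minus the interior of $Y^{5/2}$. Under the conditioning, the metric in $V_0$ is known and the metrics in the $V_i$ are independent.

We first simulate $F$. Cover the sets $Y_i^{15/4}\setminus Y_i^{13/4}$ by small rational squares. Light the sources of $F$ in $V_0$. At each multiple of a small rational $\eta$, ask each region which squares it has reached, and light these squares in the other region containing them. Answer the question ``$\ms T(S)<t$'' of $F$ using threshold $t-\eta$ in $V_0$.

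A fixed path changes region finitely often, and each change delays it by at most $\eta$. So a true answer ``yes'' is reproduced when $\eta$ is small. For fixed $\eta$, a simulated path makes boundedly many jumps within squares. As the mesh tends to zero, such paths converge along a subsequence to true paths which are no longer. So a true answer ``no'' is also reproduced. By dominated convergence, we may assume that $F$ is a finite tree which interleaves rational probes of the $V_i$.

For a history $\omega_i$ of region $i$, let $v_i(\omega_i)$ be the supremum of $|\E[K_i\one_{\omega_i}F_i]|$ over allowed continuations $F_i$. Lighting a set does not increase $v_i$. After a question, the values for the two answers sum to at most the previous value. By independence and induction from the leaves, the subtree at histories $(\omega_i)$ contributes at most $\prod_iv_i(\omega_i)$. At the root this is the claim. The last assertion holds because the sets $Y_i^5$ are disjoint.
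\end{proof}

The bound extends to mixtures and bounded pointwise limits of probes. These include continuous functions, bounded by $1$, of the arrival times at finitely many targets from common sources.

\subsection{Compactness}

\begin{lem}\label{lem:compact}
Let $b=[0,1)^2$, let $B$ be a level-$L_0$ block containing it, and let $O=B_{3000}$. Let $J_n$ be insertions on $b$ with $\|J_n\|_b\le1$. Use the field $\Phi_{L_0}$. Suppose that for a.e.\ value of the shells above $1$ and of the noise outside $O$, the conditional expectation of
\[
J_n\Psi(\ms T(y_1),\dots,\ms T(y_k))
\]
tends to zero. This is assumed for every compact $V\supset O$, all point sources and targets $y_i$ outside $O$, all starting times, and all $\Psi\in C_c^\infty$. Then $\|J_n\|_B\to0$.
\end{lem}
\begin{proof}
\step{Step 1: removing the coarse field.} Let $\zeta=\Phi_{L_0}-\Phi_1$. By Lemmas~\ref{lem:product} and~\ref{lem:CM},
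\[
\|J_n\|_{B,\varphi}\le\E\,\mc G(\varphi+\zeta,b)\le C\exp(C\kappa[\varphi]_B^2/L_0^2).
\]
If $L_0$ is a large enough constant, this is negligible relative to $\mc G_{L_0}(\varphi,B)$ as $[\varphi]_B\to\infty$. If $[\varphi]_B$ is bounded, then $\varphi$ is a constant, which only rescales time, plus a bounded shift of shell $L_0$.

Let $\mc H$ be generated by all the noise except the shells $\le1$ over $B_{8000}$. By Cameron--Martin and Cauchy--Schwarz, it suffices to show that $\sup_F|\E[J_nF\mid\mc H]|\to0$ in $L^2$, where $F$ ranges over level-$L_0$ probes. This variable is at most $\Gamma=\mc G(\zeta,b)\in L^2$, so we may fix $\mc H$. By Lemma~\ref{lem:product}, every probe outside $b^3$ which is chosen independently of the noise over $O$ has $|\E[J_nF]|\le\Gamma$.

\step{Step 2: reduction to a network.} By Proposition~\ref{prop:every}, the closed annuli with radii $4000,5000$ and $6000,7000$ have complete families of wires. We call these \emph{inner} and \emph{outer} wires. There are countably many possible families, so it suffices to work on the event that a given pair is complete.

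Decompose the noise into independent Gaussian amplitudes $u_i$ of the bump functions of these wires and a remainder. Condition on the remainder outside $O$. After a further countable partition, each $u_i$ lies in an interval on which the gates are fixed. Let $d_i$ be the least length of a path in the wire's ball which joins its gates and meets the closure of its $\ms C'$. It is a bi-Lipschitz function of $u_i$, so $(d_i)$ has a sub-probability density on our event.

Remove the open cores, and consider three overlapping regions: $V_{\rm in}$ inside radius $5000$, $V_{\rm mid}$ between radii $4000$ and $7000$, and $V_{\rm out}$ outside radius $6000$. By completeness, a geodesic between sets used by $F$ consists of passages through wires, of lengths $d_i$, and pieces which each lie in one region. Only the metric in $V_{\rm in}$ is still random. It contains only inner gates, and $V_{\rm out}$ contains only outer gates. So $F$ is an observable of this network.

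Approximate the density of $(d_i)$ in $L^1$ by a finite combination of uniform laws on cubes. The error costs at most $\Gamma$ times its $L^1$ norm, since averages of network observables over cubes are limits of mixtures of probes on $V_{\rm in}$, as explained in Step 3. So we may take $d_i$ independent and uniform on $[\alpha_i,\alpha_i+\eta]$, with $\alpha_i,\eta$ positive and rational.

A wire matters only in the direction in which it is first entered. We may therefore replace it by two directed \emph{channels} with independent delays. A channel whose entrance is reached at time $\ms T_c$ lights its exit at time $\ms T_c+d_c$.

\step{Step 3: rounding.} Let $\eta'=\eta/N$ with $N$ large and $\alpha_i\in\eta'\Z$. Define a second process, in which channel $c$ lights its exit at time $\wt{\ms T}_c+d_c$. Here $\wt{\ms T}_c\in\eta'\Z$ is the minimum of the following approximate arrival times.
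\begin{itemize}
\item In $V_{\rm out}$, the arrival time rounded up to $\eta'\Z$.
\item In $V_{\rm mid}$, the same, after all exit times have been rounded down.
\item In $V_{\rm in}$, the time $\eta'\lceil\ms T/\eta'+Z\rceil$, where $Z$ is independent with a smooth density on $[0,1]$.
\end{itemize}
Given the same earlier exit times, $|\wt{\ms T}_c-\ms T_c|\le4\eta'$. So the two laws of the next exit time share the uniform law on $[\ms T_c+\alpha_c+4\eta',\ms T_c+\alpha_c+\eta-4\eta']$, with weight exactly $1-8/N$. Toss an independent coin for each channel to decide whether to use this common part. If all coins succeed, the processes coincide.

Given any outcome of the coins, each process is a limit of mixtures of probes on $V_{\rm in}$. Indeed, arrival times can be read to any precision by questions, the exit laws depend on them continuously in total variation, and the delays are bounded below. Hence the two values of $\E[J_nF]$ differ by at most $16\Gamma/N$ times the number of channels, uniformly in $F$.

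\step{Step 4: finite rank.} In the second process, the exit times of inner channels are $\eta'(m_c+U_c)$. The $m_c$ are integers. The $U_c$ are independent, uniform on $[0,1]$, and seen only by $V_{\rm in}$. Given the $m_c$, the probability that $V_{\rm in}$ returns given rounded arrival times is an average over $(U_c)$ of functions $\Psi(\ms T(y_1),\dots,\ms T(y_k))$ as in the hypothesis. Here the $y_i$ are the inner gates.

The distances between these gates are bounded by using paths in the annulus. So only a bounded time window after the first inner exit matters. Up to translation in time, there are finitely many possible lists of inputs and outputs. The first inner exit time does not depend on $V_{\rm in}$. Therefore the conditional mean of $F$ is a constant plus $\sum_jc_jg_j$, where $|c_j|\le1$ and the finitely many averages $g_j$ do not depend on $F$. By hypothesis $\E[J_ng_j]\to0$. Now let $N\to\infty$.
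\end{proof}

\subsection{Linear response}

\begin{lem}\label{lem:resp}
Consider a setting with $O_0\supset[0,1]^2$ and several targets, with distances $X_1,\dots,X_k$. Let $\Psi\in C_c^\infty$, or let $k=1$ and $\Psi(x)=x\wedge T$. Let $r_n\to0$, let $K_n$ be insertions on $Y_0$ of norm at most $1$, and let $R_n$ be rectangles of sites of $r_n\Z^2$ in the unit square. Then
\[
\sum_{z\in R_n}\E[K_{n,z}\Psi(X_1,\dots,X_k)]
\]
is bounded. It tends to zero if the area of $R_n$ does, or if $\beta(K_n)=0$ at scale $r_n$.
\end{lem}
\begin{proof}
We omit the index $n$ from $r$ and $K$. First take $\Psi=X\wedge T$.

\step{Step 1: conversion to the rooted measure.} Since $K_z$ has mean zero, we can subtract $X^\circ(z,100r)\wedge T$. What remains is at most $\Delta(z,100r)$ in modulus. Let $\Gamma_z=\mc G(\psi_r,z+rY_0)$, which has bounded size as $\kappa$ is small. Fix a large $m$, and let $\E_z$ denote conditional expectation given the noise outside $\mc C(z,2^mr)$. By Lemma~\ref{lem:product},
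\[
A_z:=\E_z[K_z(X\wedge T)]\quad\text{satisfies}\quad|A_z|\le\E_z[\Gamma_z\mu_z].
\]
So \eqref{eq:dom} gives boundedness. Let $\mc B_z=B_{2^{m+2}r}(z)$ and $\ell_z=\E_z[\one_{X<T}\ell(\mc B_z)]$. Apply \eqref{eq:dom} with $\ms Y_z=\one\{|A_z|>C'\ell_z\}$, for a large constant $C'$. It shows that these sites contribute at most $C4^{-m}+o(1)$ to $\sum_z\E|A_z|$. Define
\[
f_n(x)=\sum_z\frac{A_z}{\ell_z}\one\{|A_z|\le C'\ell_z\}\one\{x\in\mc B_z\},
\]
which is bounded by $C4^m$. Suppose $\ms Y_z$ are bounded, determined outside $\mc C(z,2^mr)$, and converge in $\nu$-measure to a variable $\ms Y$ for the sites near the root. Pass to a subsequence along which $R_n$ converges to a rectangle $R$. Its boundary is $\nu$-null, so
\begin{equation}\label{eq:resp}
\sum_{z\in R_n}\E[\ms Y_zA_z]=\nu[\ms Y\one_Rf_n]+O(4^{-m})+o(1).
\end{equation}
This settles the case of vanishing area.

\step{Step 2: $f_n$ is local.} Fix a $\nu$-typical configuration and a small $\rho$. By Proposition~\ref{prop:every}, the geodesic meets the open cores of two wires in $B_\rho(x)$, one before and one after $x$, whose balls do not contain $x$. Change the metric arbitrarily in a much smaller ball around $x$. By Lemma~\ref{lem:loop} and \eqref{eq:unique}, the new geodesics converge to the old one in $B_\rho(x)$ as this ball shrinks. So they contain both strands, and they visit the small ball only in between.

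The same is true for the distance in $\ol B_\rho(x)$ between the two ends of the arc of the geodesic through $x$. Thus for large $n$, the value of $f_n$ is unchanged if we compute it with this local distance in place of $X$. The local version is invariant under adding constants to the field and under translation by $r\Z^2$. It is given by the same rule in every setting. We may let $\rho\to0$ slowly, so that it agrees with $f_n$ outside a set of vanishing $\nu$- and $\nu_0$-measure.

\step{Step 3: the limit is constant.} Pass to a subsequence along which the local versions converge weakly in $L^2(\nu)$ and $L^2(\nu_0)$. By Mazur's lemma, convex combinations of their tails converge a.e. The level sets of the limit are germ events. So by Proposition~\ref{prop:01} it is a constant, the same for $\nu$ and $\nu_0$. If $\beta(K_n)=0$, then \eqref{eq:resp} in the reference setting shows that this constant is $O(4^{-m})$. Hence \eqref{eq:resp} tends to zero as $n\to\infty$ and then $m\to\infty$.

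\step{Step 4: smooth $\Psi$.} Take $T$ beyond the support of $\Psi$. Let $\ms Y_z^i$ be $\partial_i\Psi$ evaluated at $(X_j^\circ(z,2^{m+3}r)\wedge T)_j$, and let $e_z=1\wedge\sum_j\Delta_j(z,2^{m+3}r)$. By Taylor's formula, $\Psi$ is the sum of $\sum_i\ms Y_z^i(X_i\wedge T)$, a term which does not depend on the noise of $K_z$, and a remainder bounded by $Ce_z\sum_i\Delta_i(z,100r)$.

By Lemma~\ref{lem:loop}, $e_z\to0$ and $\ms Y_z^i\to\partial_i\Psi(X_1,\dots,X_k)$ near the root of each geodesic. So the linear terms are covered by \eqref{eq:resp}. By Lemma~\ref{lem:product} and \eqref{eq:dom}, the remainder contributes $O(4^{-m})+o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:contr}]
The bound for $\beta$ is part of Lemma~\ref{lem:resp}. Let $M(L)$ be the supremum of $\|\sum_{z\in R}K_z\|_B$ over all $R$ and all $K$ of norm at most $1$. It is finite by Lemmas~\ref{lem:reg} and~\ref{lem:product}. Each such sum splits into $L_0^2$ sums over blocks of level $L/L_0$, which we rescale to unit size.

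Suppose $M(L)\to\infty$ along a sequence of record values. Divided by $M(L)$, the smaller sums have norm at most $1$. By the boundedness in Lemma~\ref{lem:resp}, they satisfy the hypothesis of Lemma~\ref{lem:compact}. So their level-$L$ norms tend to zero, a contradiction. Hence $M$ is bounded.

The same two lemmas now show that the norm tends to zero, uniformly, when $\beta(K)=0$ or $R$ is thin. For general $K$, subtract $\beta(K)\ms S$.
\end{proof}

\section{The renormalization group flow}\label{sec:RG}

\subsection{Changing the variance}

Let $W'_r$ be a white noise on $\C\times[\tau r,2\tau r]$ with the same intensity as $W_r$. Define a random shift of shell $r$ by
\[
\mc SW'_r(y,u)=\int_{t\in[u/2,u]}t^2\ms k_t(y-y')\,W'_r(dy',dt).
\]
It has bounded pointwise variance and range at most $r/100$, and $\mc S$ is a bounded operator. The field $\mc K\mc SW'_r$ has kernel $\ms k'=\int_1^2\ms k_u*\ms k\,du/u$. So its sum over all $r$ is $\|\ms k'\|_2$ times a GFF.

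Fix a large $L$. For $s,a\in\C$ and a level-$L$ block $B$, let $v$ be $s\mc SW'$ in the shells in $(1,L]$, plus the constant $a$ in shell $L$, all restricted to $B$. Set
\[
\mc E_B(s,a)=\exp\Big(\langle W,v\rangle-\tfrac12\int v^2\Big).
\]
This has conditional mean $1$ given $W'$. In each fixed $L^q$, it is holomorphic near $0$ and equals $1+a\ms S_B+O(|s|+|a|^2)$, where $\ms S_B$ is the level-$L$ version of $\ms S$.

Given counterterms $a_1,a_2,\dots$, use $\mc E(s,a_m)$ on the blocks of level $L^m$. For such a block $B$, let $\rho_B$ be the product of these factors over $B$ and all its sub-blocks of levels $L,\dots,L^{m-1}$. Define $K_m(Y)=\prod_{B\subset Y}(\rho_B-1)$, rescaled to level $1$. This is an insertion which factorizes over components. For each polymer $\Lambda$,
\begin{equation}\label{eq:exp}
\prod_{B\subset\Lambda}\rho_B=1+\sum_{\emptyset\ne Y\subset\Lambda}K_m(Y).
\end{equation}
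We have $K_0=0$. With $Y$ and $Z$ polymers of levels $1$ and $L$, possibly empty,
\begin{equation}\label{eq:rec}
K_{m+1}(Y')=\sum_{\ol Y\cup Z=Y'}K_m(Y)\prod_{B\subset Z}(\mc E_B(s,a_{m+1})-1).
\end{equation}

\begin{prop}\label{prop:flow}
There are $L$ and $A$ such that for each small $\delta>0$ there is $s_0>0$ with the following property. There are even holomorphic functions $a_m(s)$ on $\{|s|<s_0\}$, with real Taylor coefficients and $|a_m|\le1$, such that for connected $Y$,
\[
\|K_m(Y)\|_Y\le\delta A^{-|Y|},\qquad\|K_{m+1}(Y)-K_m(Y)\|_Y\le9^{-m}A^{-|Y|},\qquad|a_{m+1}-a_m|\le C9^{-m}.
\]
\end{prop}

\subsection{Proof of Proposition~\ref{prop:flow}}

Call a connected polymer \emph{small} if $|Y|\le4$. Other connected polymers satisfy $|\ol Y|\le\frac45|Y|$ once $L\ge440$. Consider translation-invariant families $K$ of insertions on connected polymers. Let $K^\flat$ be the sum of $K(Y)$ over the small $Y$ whose lexicographically first block is at the origin. This is an insertion on $Y_0$. For a small $\eta$, set
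\[
N(K)=\max\Big\{\sup_YA^{|Y|}\|K(Y)\|_Y,\ \eta^{-1}A|\beta(K^\flat)|\Big\}.
\]
Define $K'$ from $K$ by \eqref{eq:rec}, with $a=a(K)$ chosen below. We show that $N(K)\le\delta$ implies $N(K')\le\delta/10$. The constants are chosen in the order $\eta=\ep$, $L$, $A$, $\delta$, $s_0$.

\step{Step 1: linear terms.} Let $K^{\rm lin}(Y')$ be the sum of $K(Y)$ over small $Y$ with $\ol Y=Y'$. If $Y'$ is one block, this is $\sum_{z\in Y'}K^\flat_z$ minus boundedly many sums over thin rectangles. Otherwise it consists of boundedly many thin sums, of polymers with $|Y|\ge|Y'|$. Proposition~\ref{prop:contr} gives
\[
\|K^{\rm lin}(Y')\|_{Y'}\le C(\ep+\eta)\delta A^{-|Y'|}.
\]
Set $a=-\beta((K^{\rm lin})^\flat)$, so that $|a|\le C(\ep+\eta)\delta/A$. Adding $a\ms S$ on single blocks preserves the last bound, with a larger $C$, and makes $\beta$ vanish. We fix $\ep=\eta$ so that $C(\ep+\eta)\le1/20$.

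\step{Step 2: other terms.} Condition on the shells in $(1,L]$. Apply Lemma~\ref{lem:product}, then Cauchy--Schwarz and Lemma~\ref{lem:reg}. The factors $\mc E_B$ are independent for non-adjacent blocks. So a term of \eqref{eq:rec} has norm at most
\begin{equation}\label{eq:term}
\|\mc E_B-1\|_{L^{18}}^{|Z|}\prod_{\text{components }Y_i}C_L^{|Y_i|}\delta A^{-|Y_i|}.
\end{equation}
For small $s_0$, $\|\mc E_B-1\|_{L^{18}}\le C_L\delta/A$. Regard the components of $Y$ and the blocks of $Z$ as \emph{items}, each weighted by its factor in \eqref{eq:term} times $2A$ for every level-$L$ block that it meets.

The large components meeting a given block have total weight at most $\delta\sum_{n\ge5}C_L^nA^{-n/5}$. This is an arbitrarily small multiple of $\delta$ if $A$ is large. All the items meeting a given block have total weight at most $C_L\delta$. So the terms with at least two items sum to at most
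\[
(2A)^{-|Y'|}\sum_{n\ge2}\frac{(C_L\delta|Y'|)^n}{n!}\le C_L\delta^2A^{-|Y'|}.
\]
Finally, $\mc E_B-1-a\ms S_B=O(|s|+|a|^2)$. Thus all terms not treated in Step 1 sum to an arbitrarily small multiple of $\delta A^{-|Y'|}$. Since $\beta$ is bounded, $N(K')\le\delta/10$.

\step{Step 3: convergence.} The map $K\mapsto K'$ is holomorphic on complex lines, and sends the $N$-ball of radius $\delta$ into that of radius $\delta/10$. By Cauchy's estimate it is $\frac19$-Lipschitz on the smaller ball. This gives the bounds. Each $K_m(Y)$ is a holomorphic $L^1$-valued function of $s$, so $a_m$ is holomorphic. The symmetries $(s,W')\mapsto(-s,-W')$ and $s\mapsto\ol s$ give the remaining assertions. \qed

\section{Identification of the limit}\label{sec:real}

Throughout this section $t=s^2$ is real, of either sign. The counterterms are then real. Its Fourier transform shows that, after averaging over $W'$, the weight \eqref{eq:exp} turns $W$ into a Gaussian noise with covariance $1+t\mc S\mc S^*$ over $\Lambda$, shifted by the counterterms. We call this the \emph{perturbed law}. Set
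\[
\lambda=(1+t\|\ms k'\|_2^2)^{1/2},\qquad\xi'=\lambda\xi,\qquad Q'=Q(\xi'),\qquad D'=D^{\xi'}.
\]

\subsection{The approximating metrics}

Away from $\partial\Lambda$ and without counterterms, the perturbed shell fields $\zeta_r^t$ are stationary with finite range. Their sum over all $r$ is $\lambda h$, where $h$ is a GFF. Let $\Theta(\ep p)$ be the fraction of the spectral density coming from the shells above $\ep$. Then $1-\Theta$ is a constant times $|p|^2$ times the spectral density of the compactly supported covariance of $\sum_{r\le1}\zeta_r^t$. So $\Theta$ is the Fourier transform of a smooth, compactly supported $\ms m$ with integral $1$. Gaussian conditioning gives
\[
\sum_{r>\ep}\zeta_r^t=\lambda\,\ms m_\ep*h+R_\ep .
\]
Here $R_\ep$ is independent of $h$ modulo constants. It is smooth and stationary, with range $O(\ep)$ and spectral density proportional to $\Theta(1-\Theta)(\ep p)/|p|^2$.

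So if the shells $\le\ep$ are left unperturbed, the perturbed metric is a constant times
\begin{equation}\label{eq:Dep}
\fD_\ep=\ep^{\xi'Q'-\xi Q}\,e^{\xi'\ms m_\ep*h+\xi R_\ep}\cdot D_{\wt\Phi_\ep},
\end{equation}
up to the smooth Weyl factor of the omitted top shells. Here $\wt\Phi_\ep$ is an independent copy of $\Phi_\ep$. We regard $R_\ep$ and $\wt\Phi_\ep$ as auxiliary randomness, and define $\fD_\ep$ for other fields in place of $h$ by the same formula. It has the same scaling rule as $D'$, with $\ep$ replaced by $\ep/r$.

By (B), at scale $\ep$ the ratios between $\fD_\ep$- and $D'$-distances across and around annuli have all moments. So they are $\ep^{o(1)}$ uniformly on bounded sets, with high probability. By Lemma~\ref{lem:chain}, for each fixed annulus and with high probability,
\begin{equation}\label{eq:crude}
\fD_\ep(\text{across})\ge\ep^{o(1)},\qquad\fD_\ep(\text{around})\le\ep^{-o(1)}.
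\end{equation}

\begin{lem}\label{lem:norm}
If $\delta$ is small enough, then for $\ep=L^{-n}$,
\begin{equation}\label{eq:norm}
\exp\Big(\xi\log4\sum_{m=1}^na_m\Big)\asymp\ep^{\xi'Q'-\xi Q}.
\end{equation}
Moreover, the $\fD_\ep$-distance around a certain fixed annulus is bounded below with probability at least $1/3$, uniformly in $n$. The constants may depend on $t$.
\end{lem}
\begin{proof}
Rescale level $L^n$ to $1$. Let $\Lambda$ be a square annulus of width $10$, and let $\A$ be its middle part of width $2$. Take small squares $S_1,S_2$ in the hole of $\Lambda$ near opposite sides, and $S_1',S_2'$ facing them outside $\Lambda$, all outside $\Lambda^3$. In a large square $V$, let $X_i=D(S_i,S_i';V)$ for $i=1,2$, and $X_3=D(S_1,S_2;V)$.

For $\Phi_1$, the variables $X_1,X_2$ are tight as $\Lambda$ grows, while $X_3\to\infty$ by a Peierls argument. Fix $\Lambda$ and $u$ so that $\{X_1\le u\}$, $\{X_2\le u\}$ and $\{X_3\ge3u\}$ each have probability at least $0.9$. By \eqref{eq:exp} and Lemma~\ref{lem:product}, the perturbation changes each probability by at most $2^{|\Lambda|}\delta$. So for small $\delta$, all three events hold with probability at least $1/2$.

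On this event the distance across $\A$ is at most $u$. The distance around $\A$ is at least $X_3-X_1-X_2\ge u$. By \eqref{eq:crude}, the ratio of the two sides of \eqref{eq:norm} is $\ep^{o(1)}$. Its logarithm is linear in $n$ up to $O(1)$, since $a_m$ converges exponentially. So it is bounded, and both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Q}]
By \eqref{eq:norm},
\[
\xi'Q(\xi')=\xi Q(\xi)-\frac{\xi\log4}{\log L}\lim_{m\to\infty}a_m(s).
\]
The limit is holomorphic in $t=s^2$, and $t\mapsto\xi'$ is an analytic coordinate near $\xi$.
\end{proof}

\subsection{Convergence to the LQG metric}

We say that length metrics $d_j$ \emph{converge} to $d$ if two conditions hold.
\begin{itemize}
\item Paths in a compact set with bounded $d_j$-lengths have uniform subsequential limits, after reparametrization. The $d$-length of a limit is at most the liminf of the $d_j$-lengths.
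\item Each path or loop of finite $d$-length is a uniform limit of paths or loops whose $d_j$-lengths converge to its $d$-length.
\end{itemize}

\begin{prop}\label{prop:conv}
Each sequence $\ep\to0$ has a subsequence along which $\fD_\ep$ converges a.s.\ to $\ms cD'_h$. The deterministic constant $\ms c$ lies in a compact subset of $(0,\infty)$ which depends only on $\xi,t$.
\end{prop}

We do not yet have a uniform lower bound for distances across annuli, so we first modify the metric. Consider the ratio of the $D'$-distance around $\A(z;2\ep,3\ep)$ to the $\fD_\ep$-distance across $\A(z;3\ep/2,2\ep)$. Let $\varpi$ be its convolution in $z$ with a smooth bump function at scale $\ep$ which is positive on $\ol B_{10\ep}$. For $\eta\in[0,1]$, let $\fD_{\ep,\eta}=(1+\eta\varpi)\cdot\fD_\ep$. We use the field $\Phi_1$ in place of $h$, and apply Sections~\ref{sec:prelim} and~\ref{sec:geo} with parameter $\xi'$. Let $\mc X(\ep,\eta)$ be the $\fD_{\ep,\eta}$-distance across $\A(\frac32,2)$.

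\begin{lem}\label{lem:U}
There is $\ep_1>0$ with the following property. Suppose $\ep_j\to0$, $\eta_j\in[0,1]$ and $c_1>0$ are such that, for each fixed $i\ge0$, $\PP[\mc X(2^i\ep_j,\eta_j)<c_1]\le\ep_1$ for large $j$. Then along a subsequence, $d_j=\fD_{\ep_j,\eta_j}$ converges a.s.\ to $\ms cD'$. The constant $\ms c$ is bounded above and below in terms of $c_1,\xi,t$.
\end{lem}
\begin{proof}
\step{Step 1: upper bound.} By Lemma~\ref{lem:chain}, a $D'$-geodesic is followed by a path whose $\fD_{\ep,1}$-length is at most $\sum_z\Gamma_z\fl(z,\ep)$. The sum is over the sites within $\ep$ of the geodesic, and $\Gamma_z$ has bounded size. By \eqref{eq:dom2}, these lengths are tight, for the part of the geodesic in a compact subset of $O_0$.

Adding a polynomial to the field confines the geodesic to a given rectangle with high probability. It changes $\fD_{\ep,\eta}$ locally by a bounded factor. Combining four rectangles, the $\fD_{\ep,\eta}$-distances around a fixed annulus are tight, uniformly in $\eta$.

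Call $(z,r)$ \emph{good} if the distance around $\A(z;2r,3r)$ for each of $d_j$ and $D'$ is at most $N$ times the distance across $\A(z;3r/2,2r)$ for the other. Take $\ep_1$ small and $N$ large, and apply Lemma~\ref{lem:scales}. For fixed $\rho$ and large $j$, with probability $1-O(\rho)$, each point of a given compact set lies in $B_r(z)$ for $c\log(1/\rho)$ good pairs with $r\in[\rho^2,\rho]$ and disjoint annuli.

\step{Step 2: a limiting length.} Consider the distances $d_j(S,S';V)$, where $S,S'$ are rational balls and $V$ is a finite union of rational squares, and the distances across and around rational annuli. Pass to a subsequence along which these converge in law, jointly with the field and the corresponding $D'$-distances. Use a Skorokhod coupling. By Borel--Cantelli, the limit has good pairs as in Step 1 for all small dyadic $\rho$.

Let $d_V(x,y)$ be the supremum of $\lim_jd_j(S,S';V)$ over $S,S'$ containing $x,y$ in their interiors. For a path $P$, let
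\[
\mc L(P)=\sup\sum_id_{V_i}(P(t_{i-1}),P(t_i)),
\]
over partitions and sets $V_i$ containing $P([t_{i-1},t_i])$ in their interiors. This is lower semicontinuous, and it is at most the liminf of the $d_j$-lengths of paths converging to $P$. By Lemma~\ref{lem:chain} applied to good pairs, $\mc L$ is within a factor $N$ of $D'$-length. Also, paths of bounded $d_j$-length are asymptotically equicontinuous.

If $\mc L(P)<\infty$, then $P$ crosses many good annuli around each $P(t_i)$. So these points are surrounded by small loops of small $d_j$-length, for large $j$. Joining nearly optimal paths in small sets $V_i$ by these loops gives paths which converge to $P$, with $d_j$-lengths tending to $\mc L(P)$. The same gluing shows that $\mc L$ is additive. Hence $\wt D=\inf\mc L$ is a lower semicontinuous length metric with length functional $\mc L$. It is $N$-bi-Lipschitz equivalent to $D'$, and $d_j$ converges to it.

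\step{Step 3: the field determines the limit.} The restrictions of $\Phi_1$ to separated compact sets have a joint law which is absolutely continuous with respect to the product law. This follows from Lemma~\ref{lem:CM}(i), after conditioning on the coarse shells. The metric $d_j$ is a local function of the field and of finite-range auxiliary randomness. So in the limit, the restrictions of $\mc L$ to disjoint open squares are conditionally independent given the field.

Take a uniformly shifted grid of mesh $\rho$. A $\wt D$-geodesic $P$ between two rational balls a.s.\ has zero length on the grid lines. So its length $Z$ is a function of these restrictions. Resampling the square $\square$ increases $Z$ by at most $N^2\mc L(P\cap\square)$. By the Efron--Stein inequality,
\[
\operatorname{Var}(Z\mid\Phi_1)\le N^4\,\E\big[Z\max_\square\mc L(P\cap\square)\,\big|\,\Phi_1\big].
\]
Given the field, $Z$ is bounded, so the right side tends to zero as $\rho\to0$. Thus $\wt D$ is a function of the field. It follows that the convergence holds in probability for the original field, and a.s.\ along a subsequence.

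\step{Step 4: the axioms.} Fix typical values of the auxiliary variables. For a distribution $g$, define $\wt D_g$ by the formulas of Step 2, with $\liminf$ in place of $\lim$. Adding a continuous $f$ to the field multiplies $d_j$-lengths by $e^{\xi'f+o(1)}$, locally uniformly. So $\wt D_g$ satisfies Weyl scaling, and is a length metric for a GFF plus a continuous function. It is local because $d_j$ is. It is translation covariant because the auxiliary randomness is stationary and the limit does not depend on it. Now (D) gives $\wt D=\ms cD'$, with $\ms c\in[N^{-1},N]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conv}]
We verify the hypothesis of Lemma~\ref{lem:U} with $\eta_j=0$. By Lemma~\ref{lem:chain}, $\mc X(\ep,1)$ is at least a constant times the $D'$-distance across a slightly smaller annulus. So for small $c_1$ and large $m$ we can define
\[
\eta(m)=\inf\{\eta\in(0,1]:\PP[\mc X(2^{-m},\eta)<c_1]\le\ep_1/2\}.
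\]
Suppose $\PP[\mc X(2^{-m},0)<c_1/2]>\ep_1$ for infinitely many $m$. Since $\sup\varpi\le2^{o(m)}$ with high probability, $\eta(m)\ge2^{-o(m)}$ for these $m$.

Hence there are $m_j\to\infty$ with $\eta(m_j)>0$ and $\eta(m_j-i)\le2\eta(m_j)$ for all $i\le j$. Otherwise, stepping backward from such an $m$ and doubling at each step would make $\eta$ exceed $1$. Let $\eta_j=\eta(m_j)/2$. Then $\PP[\mc X(2^{-m_j+i},\eta_j)<c_1/5]\le\ep_1$ for $i\le j$. So by Lemma~\ref{lem:U}, $\fD_{2^{-m_j},\eta_j}\to\ms cD'$ along a subsequence.

On the other hand, $\PP[\mc X(2^{-m_j},\eta_j)<c_1]>\ep_1/2$. This forces $\ms c\le Cc_1$, with $C$ independent of $c_1$. Since $\fD_\ep\le\fD_{\ep,\eta}$, distances around annuli for $\fD_{2^{-m_j}}$ are asymptotically at most $Cc_1$ times those for $D'$. After rescaling so that $\ep$ is a power of $L$, this contradicts Lemma~\ref{lem:norm} for small $c_1$. So Lemma~\ref{lem:U} applies with $\eta_j=0$. Weyl scaling transfers its conclusion from $\Phi_1$ to $h$.
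\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We have proved Theorem~\ref{thm:Q}. For Theorem~\ref{thm:law}, we cut holes of size $L^{-k}$ around the marked points $x,y_0,\dots,y_n$. The resulting functions of $t$ grow at most exponentially in $k$ on a complex disk, and converge exponentially on its real diameter. This is enough for analyticity.

\subsection{Marked points}

Fix a large $k$ and let $N>k$. Perturb the shells in $(L^{-N},L^k]$ over $[-L^k,L^k)^2$ as in Section~\ref{sec:RG}, with two changes.
\begin{itemize}
\item Leave the shells $\le L^{-k}$ unperturbed over the \emph{holes}. These are the blocks of level $L^{-k}$ within distance $3L^{-k}$ of a marked point.
\item Write $f/\xi=\mc Kw$, and add $w$ to the shift $v$. This affects a bounded number of factors $\mc E_B$.
\end{itemize}
Let $g_{k,N}(t)$ be the integral of the observable $G(\cdots)$ of \eqref{eq:main} against this weight. The observable is computed with the distances of $D_{\Phi_{L^k}}$ in $V=[-10L^k,10L^k]^2$. By evenness in $s$, $g_{k,N}$ is holomorphic for $|t|<s_0^2$.

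\begin{lem}\label{lem:growth}
We have $|g_{k,N}(t)|\le C^k$, with $C$ independent of $k,N,t$.
\end{lem}
\begin{proof}
Allow probes to light marked points and to ask about them. Lemma~\ref{lem:product} remains true, with each marked point handled in a region containing it. The observable is a limit of such probes. Call a point \emph{special} if it is marked, or if it is the center of a block whose factor $\mc E_B$ involves $w$. Let $j(Y)$ be the number of special points in $Y^3$.

We claim that from level $L^{-k}$ on, the terms $K(Y)$ for connected $Y$ have norm at most $M^{j(Y)}\delta A^{-|Y|}$, where $M$ grows by a bounded factor per level. At level $L^{-k}$ this holds with $M=1$, since $K(Y)=0$ if $Y$ contains a hole. At later levels, if $j(Y')=0$, then $K(Y')$ and its norm are those of Proposition~\ref{prop:flow}.

If $j(Y')\ge1$, bound every term of \eqref{eq:rec} by \eqref{eq:term}, including the linear ones. The components have disjoint neighborhoods, so the extra factor is at most $CM^{j(Y')}$. The sum is then at most $CM^{j(Y')}\delta A^{-|Y'|}$, which proves the claim. There are $2k$ levels, and \eqref{eq:exp} has boundedly many terms at the top.
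\end{proof}

\begin{lem}\label{lem:real}
Let $g(t)$ be the value of \eqref{eq:main} at $\xi'$. There is $c>0$ such that for each small real $t$,
\[
\limsup_{N\to\infty}|g_{k,N}(t)-g(t)|\le C(t)e^{-ck}.
\]
\end{lem}
\begin{proof}
\step{Step 1: leaving a hole.} Rescale $\rho=L^{-k}$ to $1$, and consider only the shells $\le1$. Let $Z$ be the distance from a marked point to the circle of radius $30$ around it. It is at most a distance $Z'$ from that point to a target outside a fixed ring $\Lambda$ of perturbed blocks. This is a limit of unmarked probes.

By Proposition~\ref{prop:flow}, $\PP[Z'>u]$ changes by at most $C9^{-j}$ if we perturb only the top $j$ levels. In that case, the perturbed and unperturbed fields can be coupled so that they differ by the counterterms and a smooth Gaussian field, which is added to one or the other according to the sign of $t$. The difference is at most $Cj$, with probability at least $1-e^{-j}$. By the tail bound preceding \eqref{eq:poly}, we get $\PP[Z>u]\le Cu^{-c}$, uniformly in $N$ and $t$.

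\step{Step 2: comparison.} Let $\Omega$ be $B_{L^{k/2}}$ with the balls of radius $10\rho$ around the marked points removed. Divide the perturbed metric by an overall constant. In $\Omega$ it then equals $e^f\cdot\fD_{L^{-N}}$, up to the Weyl factor of the shells above $L^k$. That factor is $1+O(L^{-k/3})$, except with probability $O(e^{-ck})$.

By \eqref{eq:norm}, in these units the distance from a marked point to the circle of radius $30\rho$ is at most $C(t)\rho^{\xi'Q'}Ze^{\xi\Xi}$. Here $\Xi$ is the maximum of the coarse field on that disk, which has Gaussian tails of variance $O(k)$.

Use Step 1 and \eqref{eq:poly}. For some $c'>0$, the following hold except with probability $C(t)e^{-ck}$, where $D'$ stands for $e^f\cdot D'_h$.
\begin{itemize}
\item For each marked point, the perturbed distance just considered is at most $\rho^{c'}$. So are the $D'$-distance to the circle of radius $30\rho$, and the $D'$-length of a loop at radii between $15\rho$ and $30\rho$.
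\item The distances $D'(x,y_i)$ are at least $\rho^{c'/2}$. They are less than half of the $D'$-distance from the marked points to $\partial B_{L^{k/2}/2}$.
\end{itemize}
The exponents are uniform in $t$, since $Q$ is continuous.

By Proposition~\ref{prop:conv}, we may assume that $\fD_{L^{-N}}\to\ms cD'_h$. A path for either metric can be rerouted along the loops, or their approximations, so that it joins the loop around $x$ to the loop around $y_i$ within $\Omega$. It can then be completed to the marked points in the other metric. Each operation costs $O(\rho^{c'})$. So as $N\to\infty$, the perturbed distances equal $\ms cD'(x,y_i)$ up to a factor $1+O(e^{-ck})$. The constant $\ms c$ cancels in the ratios, and $G$ is bounded and Lipschitz.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
By Lemma~\ref{lem:growth} and Montel's theorem, $g_{k,N}$ has a holomorphic subsequential limit $g_k$ as $N\to\infty$. The functions
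\[
u_k=k^{-1}\log|g_{k+1}-g_k|
\]
are subharmonic and uniformly bounded above on the disk. By Lemma~\ref{lem:real}, $\limsup_ku_k\le-c$ at each point of a real segment around $0$.

Integrate against harmonic measure in the disk slit along this segment, and apply Fatou's lemma. This gives $\limsup_ku_k\le-c/2$ on a complex neighborhood of $0$. By Hartogs' lemma, $u_k\le-c/3$ uniformly on a smaller neighborhood, for large $k$. So $g_k$ converges there to a holomorphic function, which equals $g$ for real $t$. Since $t\mapsto\xi'$ is an analytic coordinate and $\xi$ was arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:det}]
By Theorem~\ref{thm:law}, the continuation from $I$ is given by $D_h^{\xi_*}$. Suppose $\wt D_h$ has the same expectations. By Weyl scaling and the Cameron--Martin formula, the difference of the two observables $G(\cdots)$ with $f=0$ is orthogonal to $e^{(h,f')_\nabla}$ for every $f'\in\mc F$. These exponentials span a dense subspace of $L^2$, so the observables agree a.s. Hence the ratios of distances from each rational point agree. By symmetry of the metrics, they are proportional on $\mathbb Q^2$. The converse is immediate.
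\end{proof}

\appendix

\section{Appendix: Gaussian estimates}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:CM}]
(i) Let $\chi$ be smooth, equal to $1$ on $[0,2\tau r]$ and to $0$ beyond $4\tau r$. Then $f=-\int\partial_t(\chi\,\ms k_t*\ms k_t*f)\,dt$. So we can take
\[
w(\cdot,t)=-t(\chi'\ms k_t+2\chi\,\partial_t\ms k_t)*f .
\]
Assign $t\in(\tau r',2\tau r']$ to shell $r'$, and $t>2\tau r$ to shell $r$. Since $\ms k$ is radial, $w=O(t^2)$, so $\|w\|<\infty$. The support properties are immediate.

(ii) Convolution with $\ms k_t$ fixes affine functions and acts triangularly on polynomials. Also the derivatives of $\mc Kw$ are bounded by $C\|w\|$ for a shift of $W_1$. This gives the first assertions.

Let $S_i(p)$ be the spectral density of $\zeta_{2^i}$, so $S_i(p)=4^iS_0(2^ip)$ and $S_0>0$. Since $\ms k_{2t}=\ms b_{2t}*\ms k_t$, for $i\ge1$ and every $n$ we have
\[
S_i(p)/S_0(p)\le C_n4^i(1+2^i|p|)^{-n}.
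\]
Suppose $\varphi=\mc Kw$ for a shift $w$ of shell $2^i$. Then $\varphi=\mc Kv$ for the shift of shell $1$ given, up to a normalizing constant, by
\[
\widehat v(p,t)=t^2\,\widehat{\ms k}(tp)\,\widehat\varphi(p)/S_0(p).
\]
By Cauchy--Schwarz, for each $y$,
\[
\|\nabla^nv(y,\cdot)\|_{L^2(t^{-3}dt)}\le C\|w\|\Big(\int|p|^{2n}\frac{S_i}{S_0}\,dp\Big)^{1/2}\le C2^{-in}\|w\|.
\]
Subtract from $v$ its Taylor polynomial in $y$ of degree $0$ or $1$, and cut it off outside a neighborhood of $b^*$. This gives the two scaling bounds.

(iii) The same formula with $\varphi=\zeta_2$ defines a stationary Gaussian $v$ with $\E\|v(y,\cdot)\|^2=C\int S_1/S_0<\infty$. Its restriction to a bounded set is a Hilbert-space-valued Gaussian variable, so its norm has Gaussian tails.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reg}]
The spectral densities of the shells sum to $C|p|^{-2}$. So $\int|\nabla\mc Kw|^2\le C_0\|w\|^2$ for every shift $w$. Define
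\[
\mc I(\varphi,Y)=\sup_w\Big\{\int_Y|\nabla(\varphi+\mc Kw)|^2-4C_0\|w\|^2\Big\},\qquad\mc G(\varphi,Y)=\exp\Big(\kappa\mc I(\varphi,Y)+\kappa\sum_{b\subset Y}\langle\varphi\rangle_b^2\Big),
\]
where $w$ ranges over shifts of the shells $\le1$. The quadratic form $\mc I$ lies between $\int_Y|\nabla\varphi|^2$ and twice this integral. It is increasing in $Y$ and additive over components. With Lemma~\ref{lem:CM}(ii), this gives the first assertions.

Let $w'$ range over shifts of the shells in $(1,L]$. The form $w'\mapsto\mc I(\mc Kw',Y)$ has norm at most $2C_0$ and trace at most $C|Y|$. For $\kappa$ small, independently of $L$, completing the square gives
\[
\E\,e^{4\kappa\mc I(\varphi+\zeta,Y)}\le C^{|Y|}\exp\sup_{w'}\Big\{4\kappa\mc I(\varphi+\mc Kw',Y)-\tfrac12\|w'\|^2\Big\}\le C^{|Y|}e^{4\kappa\mc I_L(\varphi,\ol Y)}.
\]
Next, $\langle\varphi+\zeta\rangle_b^2\le2\langle\varphi\rangle_b^2+2\langle\zeta\rangle_b^2$. By Lemma~\ref{lem:CM}(ii),
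\[
\sum_{b\subset Y}\langle\varphi\rangle_b^2\le CL^{-2}\sum_{B\subset\ol Y}\langle\varphi\rangle_B^2,\qquad\sum_{b\subset Y}\langle\zeta\rangle_b^2\le C\sum_{i=1}^{\log_2L}2^{-i}\sum_{B}[\zeta_{2^i}]_B^2,
\]
where the last sum is over the blocks of level $2^{i-1}$ which meet $Y$. The variables $[\zeta_{2^i}]_B$ are independent for different $i$, have finite range of dependence in $B$, and have Gaussian tails. So $\E\exp(8\kappa\sum_b\langle\zeta\rangle_b^2)\le C_L^{|Y|}$ for small $\kappa$. Cauchy--Schwarz finishes the proof.
\end{proof}

\end{document}
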